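\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\L{{\mathcal L}}
\def\V{{\mathcal V}}
\def\E{{\mathcal E}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cH{{\mathcal H}}
\def\rank{\operatorname{rank}}
\def\tr{\operatorname{tr}}
\def\ch{\operatorname{ch}}
\def\Sing{\operatorname{Sing}}

\begin{document}
\begin{center}
{\bf THE SIZE OF THE ALEXANDER MODULES} \\
{\bf OF HYPERSURFACE COMPLEMENTS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip1truecm

\section{Introduction}

Let $V\subset \P^{n+1}$, $n\geq 2$, be a hypersurface of degree $d\geq 2$ with isolated singularities. Remove a hyperplane transversal to $V$, call $X\subset\C^{n+1}$ the remaining part of $V$, and put $M_X=\C^{n+1}\setminus X$. The first homotopy group of $M_X$ which depends on the singularities is $\pi_n(M_X)$. Extending Zariski's work on plane curves, Libgober [Li] studied this group as a module over $\Z[t,t^{-1}]$. Its Alexander polynomial
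$$\Delta_V(t)=\prod_{\lambda^d=1}(t-\lambda)^{\delta(\lambda)}$$
has degree $\dim \pi_n(M_X)\otimes\C$, and it depends on the position of the singular points as well as on their types. How large can it be?

The general estimates come from the two divisibility theorems of [Li]. Dimca and N\'emethi [DN] deduced both from the monodromy representation of an equation of $X$. If $\mu$ is the total Milnor number of $V$, these theorems give
$$\delta(\lambda)\leq (d-1)^n,\qquad \deg\Delta_V\leq \mu\leq (d-1)^{n+1}.$$
For cuspidal plane curves, Cogolludo-Agust\'{\i}n and Libgober [CL] and Kloosterman [Kl1] improved the constant in the corresponding linear bound. For nodal hypersurfaces, $\deg\Delta_V$ is the defect of a linear system, see [D1], [DS], and [JS] for recent work on the defect. Here one knows in important cases how many nodes are needed for a non-zero defect [Ch], [Kl2], and there are upper bounds for Fano threefolds [Ka]. To our knowledge, the two orders of growth displayed above had not been lowered.

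We show that the divisibility theorems lose a whole factor $d$ when the singularities are rational or of bounded multiplicity. Let $\nu(\lambda)$ be the number of Jordan blocks with eigenvalue $\lambda$ in the local monodromies of $V$. The main result, Theorem \ref{main}, says that for {\em arbitrary} isolated singularities
\begin{equation*}
\delta(\lambda)\ \leq\ (d-1)^{n-1}\cdot\frac{\mu+\nu(\lambda)}{d^2(d-1)^{n-1}-\mu-\nu(\lambda)}.
\tag{$*$}
\end{equation*}
This is an equality for the Segre cubic, the Burkhardt quartic, the Kummer quartics and the Barth sextic. It has three consequences, in which $C_n$ depends only on $n$.

\vspace{1mm}

(a) If the singularities are rational, then $\delta(\lambda)\leq C_nd^{\,n-1}$ for every $\lambda$, and $\deg \Delta_V\leq C_nd^{\,n}$. The Milnor numbers need not be bounded.

(b) If the singularities have multiplicity at most $m$, then
$\deg\Delta_V\leq C_nm^{n+1}\mu/d\leq C_nm^{n+1}d^{\,n}$.

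(c) Consider a polynomial of degree $d$ whose top form has an isolated singularity. If one fiber is omitted, the Alexander modules of all the other fibers have total rank less than $4(d-1)^n$.

\vspace{1mm}

\noindent The exponents of $d$ in (a) and (b) are optimal in every dimension, see \ref{sharp}. The constants are not optimal, cf.\ \ref{question}.

Behind $(*)$ there is an inequality valid for every simple perverse sheaf on a projective space, Theorem \ref{perv}. It bounds the product of the primitive Betti numbers in the middle degree and in the degree just below it. In particular it applies to the intersection cohomology of every irreducible projective variety.

The proof rests on Mochizuki's Bogomolov--Gieseker inequality [Mo2] for the filtered local systems introduced by Simpson [Si]. Inequalities of this kind have long been used to restrict the singularities of curves and surfaces, see [Mi], [La], [Pa]. Testing Bogomolov's inequality on a non-split extension is also a familiar idea, from Reider's method [Re]. We apply it to the extension of local systems defined by all the classes of the Alexander module at once.

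Section 2 expresses the Alexander polynomial in terms of perverse sheaves. In section 3 we prove a Pl\"ucker type inequality for local systems on the complement of an arbitrary plane curve, and in section 4 we pass from it to perverse sheaves on $\P^N$. Section 5 contains $(*)$, (a), (b) and a result for non-isolated singularities. Polynomial maps are treated in section 6, and the examples are in section 7.

\section{Topological preliminaries}

\subsection{The Alexander polynomial}\label{alex}
All cohomology groups have complex coefficients. Let $g=0$ be an equation of $V$, and set $M_V=\P^{n+1}\setminus V$ and $F'=\{g=1\}\subset\C^{n+2}$. For $\lambda^d=1$, let $L_\lambda$ be the rank one local system on $M_V$ with monodromy $\lambda$ around $V$. The module $\pi_n(M_X)\otimes \C$ is isomorphic to $H_n(F')$ with its monodromy action, see [Li] and [DN], (5.8). Since $F'\to M_V$ is a cyclic covering of degree $d$, we get
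$$\delta(\lambda)=\dim H^n(M_V,L_\lambda).$$
For $x\in\Sing V$, let $\mu_x$ be the Milnor number and $T_x$ the monodromy on the $n$-th cohomology group of the local Milnor fiber. We put
$$\mu=\sum_x\mu_x,\qquad \nu(\lambda)=\sum_x\dim\ker(T_x-\lambda),\qquad \rho=(d-1)^{n-1}.$$
Note that $\sum_\lambda\nu(\lambda)\leq\mu$. None of the numbers attached to $\lambda$ in this paper changes if $\lambda$ is replaced by $\bar\lambda$.

\subsection{Linear sections of perverse sheaves}\label{sections}
We refer to [BBD] and [D2] for perverse sheaves. The decomposition theorem and the hard Lefschetz theorem hold for all semisimple perverse sheaves by [Mo1]. The sheaves in sections 5--7 are of geometric origin, and for them these two theorems are in [BBD].

Let $K$ be a simple perverse sheaf on $\P^N$, $N\geq2$. Choose a generic flag $\P^N=\Pi_0\supset\Pi_1\supset\cdots$, where $\Pi_k$ is linear of codimension $k$ (and empty for $k>N$). Then $K_k=K|_{\Pi_k}[-k]$ is a semisimple perverse sheaf. Write
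$$h^j_k=\dim H^j(\Pi_k,K_k),\qquad h^j=h^j_0,\qquad \chi_k=\sum_j(-1)^jh^j_k.$$
The weak and hard Lefschetz theorems give
\begin{equation*}
h^j_k=h^{-j}_k=h^{j-k}\quad\mbox{for } j<0.
\tag{1}
\end{equation*}
They also show that the following integers are non-negative:
$$p_0=h^0-h^{-2},\qquad p_1=h^{-1}-h^{-3},\qquad v_k=h^0_k-h^{-k}\quad (k=1,2,3).$$
Thus $p_0$ and $p_1$ are the dimensions of the {\em primitive} cohomology of $K$ in degrees $0$ and $-1$, and $v_k$ is the dimension of the {\em vanishing} cohomology of the section $\Pi_k$. Put $\epsilon=h^{-2}-h^{-3}$. From (1) we obtain
\begin{equation*}
\begin{aligned}
\chi_0+\chi_1&=p_0+v_1-p_1+\epsilon,\\
\chi_1+\chi_2&=v_1+v_2+p_1-\epsilon,\\
\chi_2+\chi_3&=v_2+v_3+\epsilon.
\end{aligned}
\tag{2}
\end{equation*}
Here $\chi_k+\chi_{k+1}$ is the Euler characteristic of $K_k$ on the affine space $\Pi_k\setminus \Pi_{k+1}$.

To the hypersurface $V$ we attach the following simple perverse sheaves on $\P^{n+1}$. For $\lambda\neq1$, $K^\lambda$ is the intersection complex of $L_\lambda$. For $\lambda=1$, $K^1=IC_V$ is the intersection complex of $V$, which is irreducible since $n\geq 2$.

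\subsection{Proposition}\label{numbers} {\em For the sheaf $K^\lambda$ one has
\begin{gather*}
p_1=\delta(\lambda),\qquad v_2+v_3=\rho,\qquad v_1+v_2=(d-1)\rho-\delta(\lambda),\\
p_0+v_1=(d-1)^2\rho-\mu-\nu(\lambda)+\delta(\lambda).
\end{gather*}}
\begin{proof}
The cohomology of $K^\lambda$ with supports in a point vanishes in degrees $\leq0$. Hence $H^{-1}$ does not change when $\Sing V$ is removed, either from $\P^{n+1}$ or from a small ball.

Let $X_k=V\cap(\Pi_k\setminus\Pi_{k+1})$. The sections $V\cap \Pi_k$ are smooth for $k\geq1$, so
$$\chi(X_k)=1+(-1)^{n-k}(d-1)^{n+1-k}\quad (k=1,2),\qquad
\chi(X_0)=1+(-1)^n\big((d-1)^{n+1}-\mu\big).$$

Suppose $\lambda\neq1$. Outside $\Sing V$, the complex $K^\lambda$ is both the extension by zero and the derived direct image of $L_\lambda[n+1]$. Therefore $h^{-1}=\delta(\lambda)$. By Artin vanishing the cohomology of $K_1$ is concentrated in degree $0$, so $h^j=0$ for $j<-1$. Thus $p_1=\delta(\lambda)$ and $\epsilon=0$. By the Wang sequence of the local Milnor fibration, the stalk at $x\in\Sing V$ is concentrated in degree $-1$, where it has dimension $\dim\ker(T_x-\lambda)$.

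Suppose $\lambda=1$. For $j<-1$ we have $h^j=b_{n+j}(\P^n)$, by (1) and the Lefschetz theorem for $V\cap\Pi_1$. Hence $\epsilon=(-1)^n$. The Gysin sequence of $V_{reg}$ in $\P^{n+1}\setminus\Sing V$ gives
$$h^{-1}=b_{n-1}(V_{reg})=\delta(1)+b_{n+1}(\P^{n+1}),$$
so $p_1=\delta(1)$. The stalk at $x\in\Sing V$ is $\C$ in degree $-n$. Its only other group is in degree $-1$; this is the $(n-1)$-st cohomology of the link, of dimension $\dim\ker(T_x-1)$.

In both cases, adding up the Euler characteristics of the stalks gives
\begin{align*}
\chi_k+\chi_{k+1}&=(d-1)^{n+1-k}+(-1)^k\epsilon\qquad (k=1,2),\\
\chi_0+\chi_1&=(d-1)^{n+1}-\mu-\nu(\lambda)+\epsilon.
\end{align*}
Now compare with (2).
\end{proof}

We also need a lower bound for $p_0(\lambda):=p_0(K^\lambda)$. Let $c\in(0,1]$ be the log canonical threshold of $V$, that is, the supremum of the $s$ for which $|g|^{-2s}$ is locally integrable on $\P^{n+1}$. If all points of $V$ have multiplicity at most $m$, then $c\geq1/m$. If $V$ has rational singularities, then $c=1$. See [Ko] for both facts. Below, $\binom{k-1}{n+1}$ is read as $0$ for $k\leq n+1$.

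\subsection{Lemma}\label{hodge} {\em
(i) If $0<k<cd$ and $\lambda=\exp(2\pi ik/d)$, then $p_0(\lambda)\geq\binom{k-1}{n+1}$.

(ii) If $V$ has rational singularities, isolated or not, then $p_0(IC_V)\geq\binom{d-1}{n+1}$.}

\begin{proof}
Let $\tilde Y\to Y$ be a resolution of a projective variety, which is an isomorphism over a dense open set $U$. By the decomposition theorem, $H^*(\tilde Y)$ and $IH^*(Y)$ have the same image in $H^*(U)$. By mixed Hodge theory, the holomorphic forms of top degree on $\tilde Y$ inject into this image.

(i) Take $Y=\{w^d=g\}\subset\P^{n+2}$ and $U=\{w\neq0\}=F'$. Let $\Omega$ be the contraction of the volume form of $\C^{n+2}$ with the Euler field. Consider the forms $P\,\Omega/w^k$, where $P$ is a homogeneous polynomial of degree $k-n-2$ on $\C^{n+2}$. They are square integrable since $k/d<c$, hence holomorphic on $\tilde Y$. They form a space of dimension $\binom{k-1}{n+1}$, contained in one eigenspace of the covering group. The corresponding eigenspace of $IH^{n+1}(Y)$ is $H^0(K^\lambda)$ or its conjugate, and has dimension $p_0(\lambda)$.

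(ii) Take $Y=V$, with $U$ disjoint from a hyperplane. The non-primitive part of $IH^n(V)$ restricts to zero on $U$. The space $H^0(\tilde Y,\Omega^n)=H^0(V,{\mathcal O}(d-n-2))$ has dimension $\binom{d-1}{n+1}$.
\end{proof}

\section{Local systems on plane curve complements}

\subsection{Filtered local systems}\label{filtered}
Let $Y$ be a smooth projective surface, $B\subset Y$ a simple normal crossing divisor, and $\L$ a local system of rank $r$ on $Y\setminus B$. A {\em weight} along a component $Z$ of $B$ is a real function $w_Z$ on the non-zero vectors of $\L$ over a punctured tubular neighbourhood of $Z$, such that each set $\{w_Z\geq s\}\cup\{0\}$ is a local subsystem there. A {\em filtered local system} is a local system with a weight along every component.

In a basis adapted to its filtration, we regard $w_Z$ as a diagonal matrix. Near a point of $Z\cap Z'$ there is a basis adapted to both filtrations. One defines
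\begin{align*}
c_1(\L)&=\sum_Z\tr(w_Z)\,[Z],\\
2\ch_2(\L)&=\sum_Z\tr(w_Z^2)\,Z^2+2\sum_{y}\tr(w_Zw_{Z'}).
\end{align*}
In the last sum $y$ runs over the double points of $B$, and $Z,Z'$ are the components through $y$. A local subsystem carries the restricted weights. Given a divisor $A$, we say that $\L$ is {\em $A$-stable} if
$$\frac{c_1(\L')\cdot A}{\rank\L'}<\frac{c_1(\L)\cdot A}{r}$$
for all local subsystems $0\neq\L'\subsetneq\L$. These are the definitions of [Mo2], section 6, where the filtrations are increasing and indexed by $-w_Z$.

\subsection{Fact}\label{BG} ([Mo2], Corollary 6.8.) {\em If a filtered local system of rank $r$ is $A$-stable for some ample divisor $A$, then $2r\ch_2(\L)\leq c_1(\L)^2$.}

\vspace{2mm}

The underlying local system is not required to be semisimple. This is essential for us.

\subsection{Definitions}\label{ab}
Let $D=\bigcup D_i\subset\P^2$ be a reduced curve, $j$ the inclusion of its complement, and $\L$ a local system of rank $r\geq1$ on $\P^2\setminus D$. For $x\in \P^2$ put $r_x=r-\dim(j_*\L)_x$. Let $r_i$ be the value of $r_x$ at the smooth points of $D$ lying on $D_i$. We define the {\em degree} and the {\em class} of $\L$ by
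$$a(\L)=\sum_ir_i\deg D_i,\qquad b(\L)=\chi(\P^2,j_*\L)-3r+2a(\L).$$
We call $\L$ {\em stable} if $a(\L')/\rank\L'>a(\L)/r$ for all local subsystems $0\neq\L'\subsetneq\L$.

For a non-trivial rank one local system and a smooth curve $D$, the numbers $a$ and $b$ are the degree and the class of $D$. The next statement is then an equality, namely Pl\"ucker's formula.

\subsection{Theorem}\label{plucker} {\em A stable local system of rank $r$, degree $a$ and class $b$ satisfies $r(a+b)\leq a^2$. The singularities of $D$ are arbitrary.}

\begin{proof}
{\em Step 1. A formula for the class.} Choose a generic point $o\notin D$. A line through $o$ is then at worst simply tangent to $D$ at a smooth point, and is not in the tangent cone of any singular point. For $x\in D$, let $\ell_x$ be the line joining $x$ to $o$, and put $a_x=\sum_ir_i\,(D_i\cdot\ell_x)_x$.

Let $\Sigma\to\P^1$ be the ruled surface obtained by blowing up $o$. The Euler characteristic of $j_*\L$ on a line $\ell$ through $o$ is
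$$2r-\sum_{x\in\ell\cap D}r_x=(2r-a)+\sum_{x\in\ell\cap D}(a_x-r_x).$$
The pull-back of $j_*\L$ to $\Sigma$ has Euler characteristic $\chi(\P^2,j_*\L)+r$. Computing this number fiber by fiber, we get
\begin{equation*}
b=\sum_{x\in D}(a_x-r_x).
\tag{3}
\end{equation*}
Only the singular points and the points of tangency contribute to this sum.

\vspace{2mm}

{\em Step 2. A model with normal crossings.} Let $C\to\P^1$ be a Galois covering by a smooth connected curve, of degree $e$, which factors through the normalization of every $D_i$. On the ruled surface $Y_0=\Sigma\times_{\P^1}C$, the pull-back of $D$ is a sum of distinct sections $\sigma$. Put $r_\sigma=r_i$ if $\sigma$ lies over $D_i$, so that $\sum_\sigma r_\sigma=a$. Each $\sigma$ is disjoint from the section lying over $o$. Hence it is numerically equivalent to the pull-back of a line, and $\sigma^2=e$.

Blow up the points common to two or more sections, repeatedly, until the strict transforms $\tilde\sigma$ are disjoint. We get a surface $Y$ with a morphism $\phi:Y\to\P^2$ of degree $e$. Let $B$ be the union of the $\tilde\sigma$ and of the reducible fibers of $Y\to C$. It is a simple normal crossing divisor. We denote the pull-back of $\L$ to $Y\setminus B$ again by $\L$.

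For a center $q$ of one of the blow-ups, let $E_q\subset Y$ be the strict transform of its exceptional curve, and $S_q$ the set of sections through $q$. Put $a_q=\sum_{\sigma\in S_q}r_\sigma$. A section meets a fiber only at a smooth point of that fiber. So $q$ lies on at most one earlier exceptional curve; if there is one, we call its center $q^-$. The centers thus form a rooted forest. We write $p\leq q$ if $q$ equals $p$ or is infinitely near to $p$.

On the surface where $q$ is a point, take a small bidisc around $q$, adapted to the fibration. Remove from it the fiber through $q$ and the sections in $S_q$. What remains is a fiber bundle over a punctured disc. The fundamental group of its fiber is a normal subgroup, generated by one meridian for each $\sigma\in S_q$. The invariants of this subgroup form a local subsystem $\L_q$ of $\L$, and its corank $r_q$ satisfies $r_q\leq a_q$.

In the same way, let $\L_\sigma$ be the invariants of the meridian of $\sigma$, near $\tilde\sigma$. Its corank is $r_\sigma$. Wherever both sides are defined,
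\begin{equation*}
\L_p\subset\L_q\ \ \mbox{for } p\leq q,\qquad \L_q\subset\L_\sigma\ \ \mbox{for }\sigma\in S_q.
\tag{4}
\end{equation*}

\vspace{2mm}

{\em Step 3. The weights.} Let $\theta_q$ be the function equal to $0$ on $\L_q$ and to $1$ elsewhere, and define $\theta_\sigma$ likewise. Put $\kappa_q=a_q/r_q\geq1$. If $r_q=0$, then $a_q=0$ as well, and we put $\kappa_q=1$. Along $\tilde\sigma$ and along $E_q$ we take the weights
$$w_\sigma=-\theta_\sigma,\qquad w_q=-\sum_{p\leq q}\kappa_p\theta_p.$$
These are weights by (4). Along the other components of $B$ we take the weight $0$.

We have $\tr w_q=-\sum_{p\leq q}a_p$. Hence $-c_1(\L)$ is the total transform of $\sum r_\sigma\sigma$, and
$$c_1(\L)^2=ea^2.$$
The terms of $2\ch_2(\L)$ fall into three groups. The self-intersections of the sections give
$$\sum_\sigma r_\sigma\tilde\sigma^2=ea-\sum_qa_q.$$
Next, $E_q^2=-1-\#\{p:p^-=q\}$, and the only intersections between exceptional curves are the points $E_q\cap E_{q^-}$. Put $w_{q^-}=0$ if $q$ is a root. The terms involving only exceptional curves then add up to
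$$-\sum_q\tr\big((w_q-w_{q^-})^2\big)=-\sum_q\kappa_q^2r_q=-\sum_q\kappa_qa_q.$$
Finally, $\tilde\sigma$ meets $E_q$ exactly when $q$ is the last center on $\sigma$ in its fiber. By (4) we then have $\tr(w_\sigma w_q)=r_\sigma\sum_{p\leq q}\kappa_p$. So these points contribute $2\sum_q\kappa_qa_q$. Altogether,
\begin{equation*}
2\ch_2(\L)=ea+\sum_q\kappa_q(a_q-r_q).
\tag{5}
\end{equation*}
All the terms of the last sum are non-negative.

\vspace{2mm}

{\em Step 4. Comparison with the class.} Let $x$ be a singular point or a point of tangency, with $r_x>0$. (If $r_x=0$, then $x$ does not contribute to (3).) Let $y\in Y_0$ lie over $x$, and let $e_y$ be the ramification index of $C\to\P^1$ at the image of $y$. Then $\sum_ye_y=e$. Choose coordinates $(s,z)$ centered at $x$, with $s$ a coordinate on $\P^1$, and write $s=t^{e_y}$ near $y$. The sections through $y$ are the Puiseux roots $z=z(t)$ of $D$ at $x$.

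If $x$ is singular, all these roots are divisible by $t^{e_y}$, because $\ell_x$ is not in the tangent cone. So there are $e_y$ successive centers, starting with $y$, through which all of them pass. If $x$ is a point of tangency, there are two roots, both divisible by $t^{e_y/2}$, and there are $e_y/2$ such centers.

For each of these centers $a_q=a_x$. Also $r_q=r_x$, since the meridians in a line close to $\ell_x$ generate the local fundamental group of $\P^2\setminus D$ at $x$. At a point of tangency $a_x=2r_x$, so that $\kappa_q=2$. In both cases, the centers over $x$ contribute at least $e(a_x-r_x)$ to (5). By (3),
$$2\ch_2(\L)\geq e(a+b).$$

\vspace{2mm}

{\em Step 5. Stability.} A general fiber of $Y\to C$ is mapped isomorphically onto a line transversal to $D$. By Zariski's theorem, $\pi_1(Y\setminus B)\to\pi_1(\P^2\setminus D)$ is therefore onto, and $\L$ has the same local subsystems on both spaces.

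Let $A$ be the pull-back of a line by $\phi$. Then $A\cdot E_q=0$ and $A\cdot\tilde\sigma=e$. So $c_1(\L')\cdot A=-e\,a(\L')$ for every local subsystem $\L'$, and $\L$ is $A$-stable. The classes $c_1(\L')$ form a finite set. Hence $\L$ is also stable for the ample divisor $kA+A_0$, where $A_0$ is ample and $k\gg0$. Fact \ref{BG} now gives $re(a+b)\leq ea^2$.
\end{proof}

\section{An inequality for perverse sheaves}

We use the notation of \ref{sections}.

\subsection{Theorem}\label{perv} {\em For every simple perverse sheaf $K$ on $\P^N$, $N\geq2$, one has}
$$(p_0+v_1)\,(p_1+v_2+v_3)\ \leq\ (v_1+v_2)^2.$$

\vspace{2mm}

In particular $p_0p_1\leq(v_1+v_2)^2$. The inequality has the shape of the log-concavity relations among sectional Milnor numbers, due to Teissier and Huh, see [Hu]. What matters here is the presence of $p_1$. If $K$ is constant, all five numbers vanish. So we assume that $K$ is not constant.

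\subsection{Proof for $N=2$}\label{plane}
Here $h^{-2}=h^{-3}=v_3=0$, and $v_2$ is the generic rank of $K$.

Assume first that the support of $K$ is a point or a curve, so $v_2=0$. There is nothing to prove unless $p_1\neq0$. In that case $K$ is the intersection complex, with constant coefficients, of an irreducible curve, say of degree $k$ and geometric genus $\gamma$. Then $p_1=1$, $p_0=2\gamma$ and $v_1=k-1$. The claim is the genus bound $2\gamma\leq(k-1)(k-2)$.

Now let $K$ be the intersection complex of a non-trivial irreducible local system $\V$ on the complement of a curve $D$. Its cohomology sheaves are $\cH^{-2}(K)=j_*\V$ and $\cH^{-1}(K)$, and the second has finite support. Put $a=a(\V)$. The Euler characteristics of $K$ on a generic line and on $\P^2$ give
\begin{equation*}
a=p_1+v_1+2v_2>0,\qquad \chi(\P^2,j_*\V)-\sum_x\dim\cH^{-1}(K)_x=p_0-2p_1.
\tag{6}
\end{equation*}

Let $W=H^{-1}(\P^2,K)$, a space of dimension $p_1$. The cosupport condition gives $H^{-1}_D(\P^2,K)=0$, so $W$ injects into $H^1(\P^2\setminus D,\V)$. This injection is the connecting homomorphism of an extension of local systems
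$$0\to\V\to\E\to W\otimes\C_{\P^2\setminus D}\to0.$$
The rank of $\E$ is $r=p_1+v_2$. For a small ball $U_x$ around a point $x$ we have the exact sequence
$$0\to(j_*\V)_x\to(j_*\E)_x\to W\to H^1(U_x\setminus D,\V).$$
The last map factors through $H^{-1}(U_x,K)=\cH^{-1}(K)_x$. Consequently $a(\E)=a$, and by (6)
$$\chi(\P^2,j_*\E)\geq\chi(\P^2,j_*\V)+3p_1-\sum_x\dim\cH^{-1}(K)_x=p_0+p_1.$$

The local system $\E$ is stable. Indeed, let $0\neq\E'\subsetneq\E$. If $\E'\cap\V=0$, then $\E'$ is constant, and its sections give non-zero elements in the kernel of the connecting homomorphism. This is impossible. So $\E'\supset\V$. Then $\E'$ has the same degree $a>0$ as $\E$, and smaller rank.

Put $v=v_1+v_2$, so that $a=r+v$ by (6). Then
$$a+b(\E)=\chi(\P^2,j_*\E)+3v\geq p_0+p_1+3v=(p_0+v_1)+r+2v.$$
By Theorem \ref{plucker}, $r(a+b(\E))\leq(r+v)^2$. Hence $r(p_0+v_1)\leq v^2$, as claimed. \qed

\vspace{2mm}

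For $N\geq3$ we project to a plane. To see that simplicity survives the projection, we use the Radon transform ${\mathcal R}(K)=Rq_*p^*K[N-1]$. Here $p$ and $q$ are the projections of the incidence variety to $\P^N$ and to the dual space $\check\P^N$. By a {\em constituent} of a complex we mean a simple factor of one of its perverse cohomology sheaves, counted with multiplicity.

\subsection{Fact}\label{radon} ([Bry], section 5; see also [KW], Chapter IV.) {\em The Radon transform of a constant sheaf has only constant constituents. If $K$ is a simple non-constant perverse sheaf, then ${\mathcal R}(K)$ has exactly one non-constant constituent $\check K$. It lies in perverse degree $0$, and it determines $K$. For the constant perverse sheaf on a hyperplane, $\check K$ is the skyscraper at the corresponding point.}

\subsection{Proof for $N\geq3$}\label{general}
Let $\tilde\P$ be the blow-up of $\P^N$ along $\Pi_3$, and $\pi:\tilde\P\to\P^2$ the projection from $\Pi_3$. The center is transversal to a Whitney stratification adapted to $K$. So the pull-back $\tilde K$ of $K$ is again a simple perverse sheaf. By the decomposition theorem,
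$$R\pi_*\tilde K=\cP\oplus\cQ,\qquad \cQ=\bigoplus_j\C_{\P^2}^{\,u_j}[2-j],$$
where $\cP$ is a sum of shifts of non-constant simple perverse sheaves.

\vspace{2mm}

{\em Claim 1. Either $\cP$ is a simple perverse sheaf, or it is a sum, possibly empty, of constant perverse sheaves on lines.}

The hyperplanes containing $\Pi_3$ form a generic plane $\Gamma\subset\check\P^N$, which is the dual of the target of $\pi$. The inverse image under $\pi$ of a line is the blow-up of the corresponding hyperplane along $\Pi_3$. Therefore the cone of the natural morphism
$${\mathcal R}(K)|_\Gamma[2-N]\to{\mathcal R}(R\pi_*\tilde K)$$
is a constant complex, with fiber a shift of $R\Gamma(\Pi_3,K)$. So the non-constant constituents of ${\mathcal R}(\cP)$ are those of the perverse sheaf $\check K|_\Gamma[2-N]$, and they lie in degree $0$.

If the support of this restriction has positive dimension, the restriction is simple. This follows from Bertini's theorem and the Lefschetz theorem for fundamental groups [GM]. Otherwise the restriction is a sum of skyscrapers. Applying \ref{radon} to the summands of $\cP$ proves Claim 1.

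\vspace{2mm}

{\em Claim 2. One has $p_0(\cP)=p_0$, \ $p_1(\cP)=p_1+v_3$, \ $v_1(\cP)=v_1$ and $v_2(\cP)=v_2$.}

The generic fiber of $\pi$ is $\Pi_2$. So by (1) we have $u_j=u_{-j}=h^{j-2}$ for $j<0$, and $u_0+v_2(\cP)=h^0_2$. The formula for the cohomology of a blow-up gives
$$h^j+h_3^{j+1}+h_3^{j-1}=h^j(\cP)+u_{j+2}+u_j+u_{j-2}.$$
We know that $h^j(\cP)=0$ for $j\leq-2$. Taking $j=-2,-1,0$ and using (1), we find in turn
$$u_0=h^{-2},\qquad h^{-1}(\cP)=h^{-1}+h^0_3-2h^{-3},\qquad h^0(\cP)=h^0-h^{-2}.$$
This gives the values of $v_2(\cP)$, $p_1(\cP)$ and $p_0(\cP)$. Over a generic line, the same formula reads
$$h^0_1+h^0_3=h^0_1(\cP)+u_1+u_{-1}.$$
Hence $v_1(\cP)=h_1^0(\cP)-h^{-1}(\cP)=h^0_1-h^{-1}=v_1$, and Claim 2 is proved.

\vspace{2mm}

If $\cP$ is simple, the theorem follows from \ref{plane} and Claim 2. In the other case $p_0(\cP)=v_1(\cP)=0$, so the left hand side of the inequality is zero. \qed

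\section{Alexander modules}

We return to a hypersurface $V\subset\P^{n+1}$ of degree $d$ with isolated singularities, $n\geq2$. Recall that $\rho=(d-1)^{n-1}$.

\subsection{Theorem}\label{main} {\em For every $\lambda$ with $\lambda^d=1$, the number $S(\lambda)=d^2\rho-\mu-\nu(\lambda)$ is at least $p_0(\lambda)+d\rho$, and in particular positive. One has
\begin{equation*}
\delta(\lambda)\leq\frac{\rho\,(\mu+\nu(\lambda))}{S(\lambda)}=\frac{d^2\rho^2}{S(\lambda)}-\rho.
\tag{7}
\end{equation*}
Moreover,}
\begin{equation*}
\deg\Delta_V\leq\frac{2d\rho\,\mu}{d^2\rho-\mu}.
\tag{8}
\end{equation*}

\begin{proof}
Write $\delta=\delta(\lambda)$ and $\nu=\nu(\lambda)$. Since $v_1+v_2\geq0$, Proposition \ref{numbers} gives $\delta\leq(d-1)\rho$. By the same proposition,
$$S(\lambda)=p_0+v_1-\delta+(2d-1)\rho\geq p_0+d\rho.$$
Theorem \ref{perv} for $K^\lambda$ reads
$$\big((d-1)^2\rho-\mu-\nu+\delta\big)(\rho+\delta)\leq\big((d-1)\rho-\delta\big)^2.$$
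The terms $(d-1)^2\rho^2$ and $\delta^2$ cancel. What is left is $\delta\,S(\lambda)\leq\rho(\mu+\nu)$, which is (7). It follows that
$$\delta\,(d^2\rho-\mu)\leq\rho\mu+(\rho+\delta)\nu\leq\rho\mu+d\rho\,\nu.$$
Sum over the $d$ values of $\lambda$ and use $\sum\nu(\lambda)\leq\mu$. This gives (8).
\end{proof}

For $\delta(\lambda)>0$, inequality (7) can also be written as
$$\frac1{\delta(\lambda)}+\frac1{(d-1)^{n-1}}\ \geq\ \frac{d^2}{\mu+\nu(\lambda)}.$$

\subsection{Theorem}\label{orders} {\em Put $C_n=4^{n+1}(n+1)!$.

(i) If the singularities of $V$ are rational, then $\delta(\lambda)\leq C_n(d-1)^{n-1}$ for every $\lambda$. In particular $\deg\Delta_V\leq C_nd^{\,n}$.

(ii) For arbitrary isolated singularities, let $c$ be the log canonical threshold and $m$ the largest multiplicity. Put $\beta=C_nc^{-(n+1)}\leq C_nm^{n+1}$. Then
$$\deg\Delta_V\leq \beta\,\mu/d\leq \beta\,(d-1)^n.$$
Moreover $\delta(\lambda)\leq\beta\,(d-1)^{n-1}$, except for fewer than $\beta$ values of $\lambda$.}

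\begin{proof}
Let $0<\gamma\leq1$, and let $k\geq\gamma d-1$ be an integer. Then
\begin{equation*}
\binom{k-1}{n+1}+d\rho\ \geq\ \frac{(2\gamma)^{n+1}}{C_n}\,d^2\rho.
\tag{9}
\end{equation*}
Indeed, if $\gamma d\leq4(n+1)$, the term $d\rho$ is already large enough. Otherwise $k-n-1\geq\gamma d/2$. The binomial coefficient is then at least $(\gamma d/2)^{n+1}/(n+1)!$, and $d^{n+1}\geq d^2\rho$.

(i) Replacing $\lambda$ by $\bar\lambda$ if necessary, write $\lambda=\exp(2\pi ik/d)$ with $d/2\leq k\leq d$. By \ref{hodge}, $p_0(\lambda)\geq\binom{k-1}{n+1}$. So \ref{main} and (9), with $\gamma=1/2$, give $S(\lambda)\geq d^2\rho/C_n$. Now apply (7).

(ii) Take $k=\lceil cd\rceil-1$ and $\lambda_0=\exp(2\pi ik/d)$. By \ref{hodge}, \ref{main} and (9), with $\gamma=c$,
$$d^2\rho-\mu\geq S(\lambda_0)\geq2d^2\rho/\beta.$$
Then (8) gives the first claim. Since $\sum\nu(\lambda)\leq\mu<d^2\rho$, fewer than $\beta$ values of $\lambda$ have $\nu(\lambda)>d^2\rho/\beta$. For all the others $S(\lambda)\geq d^2\rho/\beta$, and (7) applies.
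\end{proof}

Every root of $\Delta_V$ is an eigenvalue of a local monodromy [Li]. So if the singularities are taken from a fixed finite list of rational types, part (i) gives $\deg\Delta_V=O(d^{\,n-1})$.

For non-isolated singularities, Theorem \ref{perv} gives the same saving for intersection cohomology, in all degrees below the middle.

\subsection{Corollary}\label{IH} {\em For each $j\geq0$ there is a constant $C'_j$ with the following property. If $V\subset\P^{n+1}$ is a hypersurface of degree $d$ with rational singularities, not necessarily isolated, and $n>j$, then $\dim IH^j(V)\leq C'_j\,d^{\,j}$.}

\begin{proof}
The case $j=0$ is clear. For $j\geq1$, take generic hyperplane sections and use the weak Lefschetz theorem to reduce to $n=j+1\geq2$.

For a perverse sheaf on $\P^{n+1}$ put $\alpha=\chi_1+2\chi_2+\chi_3$. This number is additive in exact sequences. For a simple perverse sheaf, (2) gives $\alpha=p_1+v_1+2v_2+v_3\geq0$.

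Now $IC_V$ is a constituent of the perverse sheaf $\Psi$ of nearby cycles of a pencil which smooths $V$. Nearby cycles commute with restriction to generic linear subspaces. So $\alpha(\Psi)$ has the value $d(d-1)^{n-1}$ computed in \ref{numbers} for a smooth hypersurface. Thus for $IC_V$ both $p_1$ and $v_1+v_2$ are at most $d^{\,n}$.

This settles the degrees $d\leq n+1$. For larger $d$, Theorem \ref{perv} and \ref{hodge}(ii) give
$$p_1\leq d^{\,2n}\Big/\binom{d-1}{n+1}=O(d^{\,n-1}).$$
Since $\dim IH^j(V)=p_1+\dim IH^{j-2}(V)$, we conclude by induction on $j$.
\end{proof}

\section{Relations to polynomial maps}

\subsection{}\label{poly}
Let $f:\C^{n+1}\to\C$, $n\geq2$, be a polynomial of degree $d\geq2$ whose top homogeneous form has an isolated singularity. The projective closure of each fiber $X_b=f^{-1}(b)$ has isolated singularities and is transversal to the hyperplane at infinity. Let $\mu_b$ and $\delta_b(\lambda)$ be its invariants.

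If $F$ is the generic fiber, then $H_n(F)$ has dimension $\sum_b\mu_b=(d-1)^{n+1}$. By [DN], sections 5 and 6, every Alexander module $\pi_n(M_{X_b})\otimes\C$ is a quotient of $H_n(F)$. It turns out that, with one exception, all these quotients together are small. Nothing is assumed about the critical points of $f$.

\subsection{Theorem}\label{stein} {\em
(i) There is a value $b_0$ such that
$$\sum_{b\neq b_0}\dim\pi_n(M_{X_b})\otimes\C\ <\ 4(d-1)^n.$$

(ii) There is a set $B_0$ of at most three values such that $\sum_{b\notin B_0}\delta_b(\lambda)<4(d-1)^{n-1}$ for every $\lambda$.}

\begin{proof}
We have $\sum\mu_b=(d-1)^2\rho<d^2\rho$. So at most one fiber has $\mu_b>d^2\rho/2$. For the others, (8) bounds the dimension of the Alexander module by $4\mu_b/d$. Summing gives (i).

At most three fibers have $\mu_b>d^2\rho/4$. For the others $S(\lambda)\geq d^2\rho/2$, and (7) gives $\delta_b(\lambda)\leq4\mu_b/d^2$. Summing gives (ii).
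\end{proof}

The exception in (i) is needed. If $f$ is homogeneous, the Alexander module of $X_0$ is all of $H_n(F)$.

\section{Examples}

\subsection{The exponents are optimal}\label{sharp}
Let $G(y_0,y_1,y_2)$ be a product of $d\geq3$ generic linear forms, and let $V$ be given by
$$G(y_0,y_1,y_2)+x_1^d+\cdots+x_{n-1}^d=0.$$
There are $\binom d2$ singular points, each of type $uv+x_1^d+\cdots+x_{n-1}^d$. They have multiplicity $2$. They are rational, since the sum of the weights exceeds $1$.

The complement of the nodal curve $G=0$ has abelian fundamental group. So $H^1(\{G=1\})$ has dimension $d-1$ and trivial monodromy. By the Thom--Sebastiani theorem for homogeneous polynomials (see [D1]),
$$H^n(F')=H^1(\{G=1\})\otimes\tilde H^{n-2}(\{x_1^d+\cdots+x_{n-1}^d=1\}).$$
Hence
$$\deg\Delta_V=(d-1)^n,\qquad \delta(\lambda)=\frac{d-1}{d}\big((d-1)^{n-1}+(-1)^n\big)\quad\mbox{for }\lambda\neq1.$$
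Thus none of the exponents of $d$ in Theorem \ref{orders} can be lowered.

Here $\mu+\nu(\lambda)\sim d^2\rho/2$ as $d\to\infty$. So for $\lambda\neq1$ the two sides of (7) are asymptotically equal, and for $n=2$ they are equal for every $d$. For $n\geq3$ we also have $\delta(1)\sim d^{\,n-1}$, so the exponent in \ref{IH} is optimal for $j\geq2$.

\subsection{Nodal hypersurfaces}\label{nodal}
Suppose that $V$ has $s$ nodes and no other singularities, and that $d$ is even if $n$ is even. The only possible root of $\Delta_V$ is $\lambda=(-1)^{n+1}$, and $\mu=\nu(\lambda)=s$. Its multiplicity $\delta$ is the defect of $V$ for $n=3$, and the defect of the double solid branched along $V$ for $n=2$. Inequality (7) becomes
$$\delta\leq\frac{2s\,(d-1)^{n-1}}{d^2(d-1)^{n-1}-2s}.$$
We compare it with the known defects of the classical examples, for which see [D1], [Ka], [CPS], [vS]. The first line is the cubic with ten nodes considered in [DN], (3.6).

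\vspace{2mm}

\begin{center}
\begin{tabular}{l|c|c|c|c|c}
 & $n$ & $d$ & $s$ & $\delta$ & bound \\ \hline
Segre cubic & 3 & 3 & 10 & 5 & 5 \\
Burkhardt quartic & 3 & 4 & 45 & 15 & 15 \\
van Straten quintic & 3 & 5 & 130 & 29 & $29+5/7$ \\
Kummer quartic & 2 & 4 & 16 & 6 & 6 \\
Barth sextic & 2 & 6 & 65 & 13 & 13
\end{tabular}
\end{center}

\vspace{2mm}

Take $n=2$. If $\delta\geq1$, the inequality gives $s\geq d(d-1)/2$, which is the bound for double solids in [Kl2]. In the other direction, Miyaoka [Mi] proved that $s\leq\frac49d(d-1)^2$ for $d\geq4$. Therefore {\em a double solid branched along a nodal surface of degree $d\geq4$ has defect less than $8(d-1)$}.

\subsection{Question}\label{question}
Some dependence on the singularities in \ref{orders}(ii) is unavoidable. A cone over a smooth hypersurface has $m=d$ and $\deg\Delta_V=(d-1)^{n+1}$. We have not determined the best dependence on $m$ and $n$, nor whether the exceptional roots really occur.

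{\em Is there an absolute constant $C$ such that $\delta(\lambda)\leq C\,m\,d^{\,n-1}$ for every $\lambda$ and every hypersurface with isolated singularities of multiplicity at most $m$?}

By (7), it would be enough to prove that $S(\lambda)\geq d^2\rho/(Cm)$.

\begin{thebibliography}{BBD}

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne: Faisceaux pervers, Ast\'erisque 100 (1982).

\bibitem[Bry]{Bry} J.-L.~Brylinski: Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques, Ast\'erisque 140--141 (1986), 3--134.

\bibitem[Ch]{Ch} I.~Cheltsov: Factorial threefold hypersurfaces, J. Algebraic Geom. 19 (2010), 781--791.

\bibitem[CPS]{CPS} I.~Cheltsov, V.~Przyjalkowski, C.~Shramov: Burkhardt quartic, Barth sextic, and the icosahedron, arXiv:1606.04372.

\bibitem[CL]{CL} J.~I.~Cogolludo-Agust\'{\i}n, A.~Libgober: Mordell--Weil groups of elliptic threefolds and the Alexander module of plane curves, J. Reine Angew. Math. 697 (2014), 15--55.

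\bibitem[D1]{D1} A.~Dimca: Singularities and Topology of Hypersurfaces, Springer, 1992.

\bibitem[D2]{D2} A.~Dimca: Sheaves in Topology, Springer, 2004.

\bibitem[DN]{DN} A.~Dimca, A.~N\'emethi: Hypersurface complements, Alexander modules and monodromy, arXiv preprint, January 2002.

\bibitem[DS]{DS} A.~Dimca, G.~Sticlaru: On the syzygies and Alexander polynomials of nodal hypersurfaces, arXiv:1111.1533.

\bibitem[GM]{GM} M.~Goresky, R.~MacPherson: Stratified Morse Theory, Springer, 1988.

\bibitem[Hu]{Hu} J.~Huh: Milnor numbers of projective hypersurfaces and the chromatic polynomial of graphs, J. Amer. Math. Soc. 25 (2012), 907--927.

\bibitem[JS]{JS} S.-J.~Jung, M.~Saito: Defect of projective hypersurfaces with isolated singularities, arXiv:2512.23522.

\bibitem[Ka]{Ka} A.-S.~Kaloghiros: The defect of Fano 3-folds, J. Algebraic Geom. 20 (2011), 127--149; erratum, ibid. 21 (2012), 397--399.

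\bibitem[KW]{KW} R.~Kiehl, R.~Weissauer: Weil Conjectures, Perverse Sheaves and $l$'adic Fourier Transform, Springer, 2001.

\bibitem[Kl1]{Kl1} R.~Kloosterman: Cuspidal plane curves, syzygies and a bound on the MW-rank, arXiv:1107.2043.

\bibitem[Kl2]{Kl2} R.~Kloosterman: Maximal families of nodal varieties with defect, arXiv:1310.0227.

\bibitem[Ko]{Ko} J.~Koll\'ar: Singularities of pairs, in: Algebraic Geometry, Santa Cruz 1995, Proc. Sympos. Pure Math. 62, Part 1 (1997), 221--287.

\bibitem[La]{La} A.~Langer: Logarithmic orbifold Euler numbers of surfaces with applications, Proc. London Math. Soc. 86 (2003), 358--396.

\bibitem[Li]{Li} A.~Libgober: Homotopy groups of the complements to singular hypersurfaces, II, Ann. of Math. 139 (1994), 117--144.

\bibitem[Mi]{Mi} Y.~Miyaoka: The maximal number of quotient singularities on surfaces with given numerical invariants, Math. Ann. 268 (1984), 159--171.

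\bibitem[Mo1]{Mo1} T.~Mochizuki: Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules, I, II, Mem. Amer. Math. Soc. 185 (2007).

\bibitem[Mo2]{Mo2} T.~Mochizuki: Kobayashi--Hitchin correspondence for tame harmonic bundles II, Geom. Topol. 13 (2009), 359--455. Numbering as in arXiv:math/0602266.

\bibitem[Pa]{Pa} D.~Panov: Polyhedral K\"ahler manifolds, arXiv:0901.1840.

\bibitem[Re]{Re} I.~Reider: Vector bundles of rank 2 and linear systems on algebraic surfaces, Ann. of Math. 127 (1988), 309--316.

\bibitem[Si]{Si} C.~Simpson: Harmonic bundles on noncompact curves, J. Amer. Math. Soc. 3 (1990), 713--770.

\bibitem[vS]{vS} D.~van Straten: A quintic hypersurface in $\P^4$ with 130 nodes, Topology 32 (1993), 857--864.

\end{thebibliography}

\end{document}
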